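\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\em Proof}.\/}{\hfill$\Box$\medskip}

\def\Zset{{\mathbb Z}}
\def\mult{\operatorname{mult}}
\def\wt{\operatorname{wt}}
\def\hgt{\operatorname{ht}}
\def\tr{\operatorname{tr}}
\def\lo{\operatorname{lo}}
\def\hi{\operatorname{hi}}
\def\bi{{\bar\imath}}

\begin{document}

\title{Root multiplicities: sails, axioms, closed worms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} We give a subtraction-free combinatorial formula for all
imaginary root multiplicities of the symmetrizable Kac--Moody algebras with
$a_{ij}a_{ji}\ge4$ for all $i\ne j$. This class contains every hyperbolic
algebra of rank two, where the multiplicity is the number of aperiodic
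2-colored cycles obeying one inequality on adjacent monochromatic strings. In
higher rank it is the number of primitive self-similar Littelmann paths.
\smallskip

{\em Keywords}\,: Hyperbolic Kac--Moody algebra, Root multiplicity, Path
model, Necklace, Lecture hall partition
\smallskip

{\em AMS Subject Classification}\, 17B67, 05E10, 05A15
\end{quote}

\section{Introduction} \label{sec:intr}

The Kac--Moody algebra of a generalized Cartan matrix $A=(a_{ij})$ is graded by
its roots, and the dimension $\mult\beta$ of a root space is called the
{\em multiplicity} of the root $\beta$. Real roots have multiplicity one, and
the multiplicities of imaginary roots are known in affine type~\cite{Kac}. To
describe them explicitly in indefinite type is a long-standing problem, going
back to Lepowsky and Moody~\cite{LM} and Feingold and Frenkel~\cite{FF}; see
the survey~\cite{CFL}.

The multiplicities can be computed by the alternating sum of Berman and
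Moody~\cite{BM} or by Peterson's recursion~\cite[Ch.~11]{Kac}. They also count
the standard Lyndon words of Lalonde and Ram~\cite{LR}, but whether a word is
standard is decided by linear algebra in the Lie algebra itself. The
hyperbolic algebras of rank two have been studied most closely. In the
symmetric case, Kang and Melville~\cite{KM} obtained closed alternating
formulas, and Kang, Lee and Lee~\cite{KLL} expressed the multiplicities through
signed counts of Dyck paths. Tingley~\cite{Ting}, using crystals and quiver
varieties, bounded them from above by the number of Dyck paths subject to
inequalities on consecutive runs. His bounds are close, but not always exact.
We know of no algebra of indefinite type for which all the multiplicities have
been exhibited as cardinalities of elementary sets.

In this paper we do this for every symmetrizable $A$ such that
\begin{equation} \label{eq:class}
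a_{ij}a_{ji}\ge 4\qquad\mbox{for all } i\ne j.
\end{equation}
The approach resembles the work of Danilov, Karzanov and
Koshevoy~\cite{DKK} on $B_2$-crystals. They assemble a crystal from ``sails''
attached at the centers of its strings. They also show that all the crystals
are cut out, by boundary conditions, of one {\em free} model of ``worms'' which
obeys local rules and has no source. We pass to a free model in infinite type,
and impose periodic conditions on it in place of boundary ones. It turns out
that the resulting {\em closed worms} enumerate the imaginary root spaces. We
borrow the two names; our objects differ from those
of~\cite{DKK}, and no theorem of that paper is used.

Our results fall into three parts. First, in rank two, we construct sails by
reflecting string lengths about the centers of their ranges. The sails account
for the real roots and for the Weyl group in the denominator identity.

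Second, we define closed worms of rank two by axioms, and prove that the
primitive ones count the imaginary root multiplicities (Theorem~\ref{tm:two}).
For a root with coprime coordinates this is a count of Dyck paths, in which
Tingley's ratio inequality is imposed cyclically.

Third, we extend the formula to arbitrary rank under~\eqref{eq:class}
(Theorem~\ref{tm:main}). This covers, in particular, the rank three hyperbolic
algebra with all $a_{ij}=-2$ for $i\neq j$. Matrices
violating~\eqref{eq:class}, such as those of the Feingold--Frenkel algebra and
of $E_{10}$, are not treated, and we do not construct bases of the root spaces.

Sections~\ref{sec:constr} and~\ref{sec:axiom} deal with rank two and rely only
on the Weyl--Kac denominator identity. Section~\ref{sec:worm} introduces the
worm model in general and proves the main theorem. Three auxiliary statements
of that section are proved in the appendices, with the help of Littelmann's
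root operators (Appendix~1) and of two results of Dyer on Bruhat intervals
(Appendix~2).

\section{An explicit construction} \label{sec:constr}

Throughout, $A$ is symmetrizable, is indexed by a finite set $I$ with
$|I|\ge2$, and satisfies~\eqref{eq:class}; our convention is
$a_{ij}=\alpha_j(\alpha_i^\vee)$. The Weyl group $W$ is then a free product of
groups of order two. By a {\em word} we mean a sequence of elements of $I$ in
which no two neighbors are equal, and we identify $W$ with the set of finite
words. For a nonempty word $u=u'i$, put $\gamma(u)=u'\alpha_i$. Every positive
real root is obtained in this way exactly once, and the height
$\hgt\gamma(u)$ is at least the length $\ell(u)$. The sum of $\gamma(u)$ over
the nonempty prefixes $u$ of $w$ is $\rho-w\rho$.

Let $Q$ be the root lattice. We work with formal series in the
$x_i=e^{\alpha_i}$. The denominator identity~\cite[Ch.~10]{Kac} can be written
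as
\begin{equation} \label{eq:den}
\Phi:=\prod_{\beta>0\ \rm imaginary}(1-e^\beta)^{\mult\beta}
=\frac{D}{\prod_{u\ne\emptyset}(1-e^{\gamma(u)})},\qquad
D:=\sum_{w\in W}(-1)^{\ell(w)}e^{\rho-w\rho}.
\end{equation}
The exponents $m_\beta$ in a product $\prod(1-e^\beta)^{m_\beta}$ are determined
by the product. So our task is to factor $\Phi$.

\medskip
{\bf Sails in rank two.}

\smallskip
In this section and the next one, $I=\{1,2\}$, and the elements of $I$ are
called {\em colors}. Put $\bi=3-i$ and $c_i=-a_{i\bi}$, so that
$s_i\alpha_\bi=\alpha_\bi+c_i\alpha_i$. The numbers
$$
\omega_i=\frac{c_1c_2+\sqrt{c_1c_2(c_1c_2-4)}}{2c_\bi}
$$
satisfy
\begin{equation} \label{eq:omega}
\omega_i+1/\omega_\bi=c_i\qquad\mbox{and}\qquad \omega_1\omega_2\ge1.
\end{equation}

An {\em $i$-sail} is a finite, possibly empty, sequence
$\lambda=(\lambda_1,\lambda_2,\ldots)$ of positive integers, colored
$i,\bi,i,\ldots$ in turn, such that $\lambda_j>\omega_k\lambda_{j+1}$, where
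$k$ is the color of $\lambda_j$. Its weight $\wt\lambda$ is
$m\alpha_1+n\alpha_2$, where $m$ and $n$ are the sums of the parts of colors 1
and 2. A sail is {\em even} or {\em odd} according to its number of parts.

\begin{prop} \label{pr:sail}
{\rm (i)} There is a bijection from the pairs $(d,\mu)$, where $d\ge0$ is an
integer and $\mu$ is an $\bi$-sail, to the $i$-sails $\lambda$, such that
$\wt\lambda=d\alpha_i+s_i\wt\mu$. If $\mu$ is nonempty, then
$\hgt(s_i\wt\mu)>\hgt(\wt\mu)$.

{\rm (ii)} There is a bijection from the pairs $(d,\mu)$ with $\mu$ even to the
odd $i$-sails $\lambda$, such that $\wt\lambda=(d+1)\alpha_i+s_i\wt\mu$.
\end{prop}

\begin{proof}
Let $i=1$. For an integer $q\ge1$, put $\lo(q)=\lfloor\omega_1q\rfloor+1$ and
$\hi(q)=\lceil q/\omega_2\rceil-1$. A part $p$ of color 1 may precede $q$ if
and only if $p\ge\lo(q)$, and may follow $q$ if and only if $p\le\hi(q)$.
By~\eqref{eq:omega},
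$$
\lo(q)+\hi(q)=c_1q,\qquad 0\le\hi(q)<\lo(q).
$$
Write a nonempty 2-sail as $\mu=(q_1,p_1,\ldots,q_r,p_r)$, with $p_r=0$ if
$\mu$ is odd. When the $q_j$ are fixed, the $p_j$ range independently over the
intervals
$$
[\lo(q_{j+1}),\hi(q_j)]\quad(j<r),\qquad [0,\hi(q_r)]\quad(j=r).
$$
A 1-sail with the same $q_j$ has one more part in front, which can be any
integer $\ge\lo(q_1)$.

Replace each $p_j$ by its mirror image $p'_j$ about the center of its interval,
and put $p'_0=\lo(q_1)+d$ in front. Then
$$
p'_0+\cdots+p'_r=d+c_1(q_1+\cdots+q_r)-(p_1+\cdots+p_r),
$$
which is the required relation of weights. For the empty $\mu$, let
$\lambda=(d)$, understood as empty when $d=0$. This gives the bijection
in~(i). The claim on heights follows by taking $d=0$, since
$p'_{j-1}\ge\lo(q_j)>\hi(q_j)\ge p_j$ for $j=1,\ldots,r$.

For (ii), do the same with the last interval replaced by $[1,\hi(q_r)]$, and
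send the empty $\mu$ to $(d+1)$.
\end{proof}

Let $E_i$ and $O_i$ be the sums of $e^{\wt\lambda}$ over the even and the odd
$i$-sails, respectively.

\begin{corollary} \label{cor:EO}
$E_1E_2-O_1O_2=\Phi$.
\end{corollary}

\begin{proof}
Let $\Sigma_i$ be the monoid generated by the weights of $i$-sails. By
Proposition~\ref{pr:sail}(i), $s_i$ maps $\Sigma_\bi$ into $\Sigma_i$ and
raises the height of each nonzero element. Hence $s_i$ defines a ring
homomorphism on series supported on $\Sigma_\bi$, and it raises the order of
any series without constant term. Put $P_i=E_i+O_i$ and $R_i=O_i/P_i$. By the
proposition,
$$
P_i=\frac{s_iP_\bi}{1-x_i},\qquad O_i=\frac{x_i\,s_iE_\bi}{1-x_i},
\qquad\mbox{whence}\qquad R_i=x_i(1-s_iR_\bi).
$$
Iterating, we obtain
$$
P_i=\prod_u(1-e^{\gamma(u)})^{-1},\qquad
R_i=-\sum_u(-1)^{\ell(u)}e^{\rho-u\rho},
$$
where $u$ runs over the words beginning with $i$. Since
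$E_1E_2-O_1O_2=P_1P_2(1-R_1-R_2)$, the result follows from~\eqref{eq:den}.
\end{proof}

\noindent
{\bf Remark 1.} Sails are a limiting case of the lecture hall partitions of
Bousquet-M\'elou and Eriksson~\cite{BME}. The product formula for $P_i$, and
the idea of reflecting every second part, are due to them. What we need in
addition is the parity statement~(ii).

\section{Axioms} \label{sec:axiom}

Let $C$ be a finite directed cycle whose edges have colors 1 and 2, considered
up to isomorphism. Its weight is $m\alpha_1+n\alpha_2$, where $m$ and $n$ count
the edges of the two colors. A maximal path of color $i$ in $C$ is called an
{\em $i$-string}. We say that $C$ is a {\em closed worm} if the following
axioms hold.

\begin{itemize}
\item[{\bf (W0)}] Both colors occur in $C$.
\item[{\bf (W1)}] If an $i$-string of length $p$ comes immediately after a
string of length $q$, then $p\le\omega_iq$.
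\end{itemize}

\noindent A closed worm is {\em primitive} if no nontrivial rotation of the
cycle preserves the colors.

\begin{theorem} \label{tm:two}
In rank two, the number of primitive closed worms of weight $\beta$ is
$\mult\beta$ if $\beta$ is a positive imaginary root, and is zero otherwise.
\end{theorem}

\begin{proof}
Fix $N$ and discard all terms of height greater than $N$. We use matrices whose
rows and columns are indexed by the pairs $(i,p)$ with $i\in I$ and
$1\le p\le N$. Let $X$ be the diagonal matrix with entries $x_i^p$. In the
position $((i,p),(j,q))$, let $J$ have entry 1 if $j\ne i$, and let $F$ have
entry 1 if $j\ne i$ and $q>\omega_jp$. All other entries are zero.

The matrix $T=X(J-F)$ records the successions of strings allowed by~(W1).
Grouping the closed walks in $-\log\det(1-T)=\sum_r\tr T^r/r$ by their
primitive periods, as in~\cite{BL}, we get
$$
\det(1-T)=\prod_{C\ \rm primitive}(1-e^{\wt C}).
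$$

On the other hand, $1-T=(1+XF)-XJ$. Since $\omega_1\omega_2\ge1$, the digraph
of $F$ has no cycle, so $\det(1+XF)=1$. Also $J=u_1u_2^{\top}+u_2u_1^{\top}$,
where $u_i$ is the indicator column of color $i$. Therefore,
$\det(1-T)=\det(1-M)$ for the $2\times2$ matrix
$$
M_{ij}=u_\bi^{\top}(1+XF)^{-1}Xu_j=\sum_{r\ge0}(-1)^r\,u_\bi^{\top}(XF)^rXu_j.
$$
A walk counted by the $r$th term, read backwards, is a $j$-sail with $r+1$
parts whose last part has color $\bi$. Thus $M_{jj}=1-E_j$, and $M_{ij}=O_j$
for $i\ne j$. So $\det(1-T)=E_1E_2-O_1O_2$, which equals $\Phi$ by
Corollary~\ref{cor:EO}.
\end{proof}

\begin{corollary} \label{cor:dyck}
Let $m\alpha_1+n\alpha_2$ be a positive imaginary root with $\gcd(m,n)=1$. Its
multiplicity is the number of sequences $(p_1,q_1,\ldots,p_k,q_k)$ of positive
integers, $k\ge1$, such that $\sum p_j=m$, $\sum q_j=n$ and, for all $j$,
$$
m(q_1+\cdots+q_j)\le n(p_1+\cdots+p_j),\qquad q_j\le\omega_2p_j,\qquad
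p_{j+1}\le\omega_1q_j,
$$
where $p_{k+1}=p_1$.
\end{corollary}

Indeed, all cycles of this weight are primitive. By the cycle lemma, each of
them can be cut at exactly one vertex so as to give a lattice path lying below
the diagonal. This path begins with color 1 and ends with color 2.

For example, let $c_1=c_2=3$, so that $\omega_1=\omega_2=(3+\sqrt5)/2$. There
are five Dyck paths for $(m,n)=(4,3)$:
$$
(4,3),\quad (3,1,1,2),\quad (2,1,2,2),\quad (2,1,1,1,1,1),\quad (3,2,1,1).
$$
Only the last one is excluded, and only by the closing inequality
$p_1\le\omega_1q_k$. So the multiplicity is 4. For $m=n=1,\ldots,5$,
Theorem~\ref{tm:two} gives $1,1,3,6,16$.

\medskip\noindent
{\bf Remark 2.} The string parametrization identifies the crystal $B(\infty)$
with the finitely supported sequences $(b_1,b_2,\ldots)$ of nonnegative
integers, colored $1,2,1,\ldots$, such that $b_{l+1}\le r_lb_l$ for $l\ge2$;
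see~\cite{Lit98,NZ}. Here $r_2=c_1$ and $r_l=c_i-1/r_{l-1}$, where $i$ is the
color of $b_{l+1}$. (For $B_2$, the corresponding cones are those used
in~\cite{DKK}.) Along each parity, the $r_l$ decrease to $\omega_1$ or
$\omega_2$. So (W1) is what remains of these inequalities infinitely far from
the source, and in this sense the model is free.

\medskip\noindent
{\bf Remark 3.} Fix the lengths $q_1,\ldots,q_k$ of the 2-strings of a closed
worm. The length of the 1-string between $q_{j-1}$ and $q_j$ ranges over the
interval $[\lceil q_j/\omega_2\rceil,\lfloor\omega_1q_{j-1}\rfloor]$,
independently of the others. By~\eqref{eq:omega}, reflecting all these lengths
about the centers of their intervals acts on the weight as $s_1$. Thus $W$ acts
on the primitive closed worms.

\section{Worm model} \label{sec:worm}

Now let $I$ be arbitrary. We shall use infinite words as well; $W$ acts on them
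by left multiplication and cancellation. A {\em step} from a word $\xi$ is the
insertion of one letter $i$, after a prefix $u$, such that the result is again
a word. The result is $s_\gamma\xi$, where $\gamma=\gamma(ui)$ is called the
{\em root} of the step. On finite words, the steps are precisely the covering
relations of the Bruhat order.

The {\em labels} of a real weight $\eta$ are the numbers $\eta(\alpha_i^\vee)$.
Limits and eigenvectors of weights will be taken modulo $W$-invariant weights.
Fix a weight $\Lambda$ whose labels are positive and linearly independent over
$\mathbb Q$. The next lemma is proved in Appendix~2.

\begin{lemma} \label{lm:eig}
Let $\xi=yz^\infty$ be a word whose period $z$ contains at least three
different letters. For some $\kappa>1$, the weights $\kappa^{-n}yz^n\Lambda$
converge to a weight $\eta$. The label $\eta(\alpha_i^\vee)$ is negative if
$\xi$ begins with $i$, and is positive otherwise. Up to a positive factor,
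$\eta$ depends only on $\xi$, and the weight attached to $w\xi$ is $w\eta$.
\end{lemma}

A {\em state} is either a pair $(v,v\Lambda)$ with $v\in W$, or a pair
$(\xi,\eta)$ as in the lemma. We call these {\em finite} and {\em periodic}
states, respectively. A step with root $\gamma$ takes a state $(\xi,\eta)$ to
the state $(s_\gamma\xi,s_\gamma\eta)$. The {\em rate} of the step is the
positive number $\eta(\gamma^\vee)$.

Let $t>0$, and consider a nonempty sequence of successive steps from
$(\xi,\eta)$ such that $t$ times the rate of each step is an integer $k_j$. Let
$\gamma_j$ be the roots of the steps, and let $g\in W$ be the product of their
reflections, so that the last state is $(g\xi,g\eta)$. The pair $(g,t)$ is
called a {\em bend} at {\em time} $t$. Its weight is
$$
\textstyle\sum_jk_j\gamma_j=t(\eta-g\eta).
$$
A {\em worm} is a finite, possibly empty, sequence of successive bends with
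strictly decreasing times. Its weight is the sum of their weights. These are
the local rules of Littelmann's path model~\cite{Lit94}, with the time allowed
to run over the whole half-line.

\medskip
{\bf Closed worms.}

\smallskip
Suppose that a nonempty sequence of steps with product $g$ leads from a
periodic state $(\xi,\eta)$ back to the word $\xi$. Then $g=yz^my^{-1}$, where
$z$ is the least period and $m\ge1$. Hence $g\eta=\kappa_g\eta$ with
$\kappa_g>1$. There are two kinds of closed worms.

\begin{itemize}
\item[{\bf (C1)}] A worm $(g_1,t_1),\ldots,(g_r,t_r)$, $r\ge1$, from a periodic
state $(\xi,\eta)$, such that $g=g_r\cdots g_1$ fixes $\xi$ and
$$
t_1>t_2>\cdots>t_r>t_1/\kappa_g.
$$
It is considered up to rescaling $\eta$ (and the times inversely), and up to
moving the first bend to the end, where it becomes $(g_1,t_1/\kappa_g)$. It is
{\em primitive} if it is not a repetition of a shorter one.

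\item[{\bf (C2)}] A pair $(y,C)$, where $C$ is a closed worm of
Section~\ref{sec:axiom} in two colors $i,j\in I$, and $y\in W$ does not end
with $i$ or $j$. Its weight is $y\wt C$, and it is {\em primitive} if $C$ is.
\end{itemize}

\noindent The first kind continues indefinitely as a path that is self-similar
under the scaling $t\mapsto t/\kappa_g$. The second kind plays the same role
for the words $y(ij)^\infty$.

\begin{theorem} \label{tm:main}
Let $A$ be symmetrizable and satisfy~\eqref{eq:class}. The number of primitive
closed worms of weight $\beta$ is $\mult\beta$ if $\beta$ is a positive
imaginary root, and is zero otherwise.
\end{theorem}

This is a finite count. There are finitely many lists $(\gamma_j,k_j)$ with
$\sum k_j\gamma_j=\beta$, and a list determines $g$, $\xi$ and, up to scaling,
$\eta$ and the times.

\medskip
{\em Example.} Let $I=\{1,2,3\}$, let $a_{ij}=-2$ for $i\ne j$, and let
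$\varphi=(1+\sqrt5)/2$. The weight attached to $\xi=(312)^\infty$ has labels
$(\varphi,\varphi^2,-1)$. Put 1 in front of $\xi$, insert 2 just after it, and
put 3 in front. We are back at $\xi$, with $\kappa_g=\varphi^6$. The roots of
the steps are $\alpha_1$, $2\alpha_1+\alpha_2$, $\alpha_3$, and their rates are
$\varphi,\varphi^2,\varphi^6$. With all $k_j=1$, this is a closed worm of
weight $3\alpha_1+\alpha_2+\alpha_3$. Exchanging 2 and 3 gives a second one.
The multiplicity is indeed 2, since this root is
$s_1(\alpha_1+\alpha_2+\alpha_3)$.

\medskip
{\bf Sails and a determinant.}

\smallskip
Consider finite states. A step $v\to vs_\theta$, where $\theta$ is a positive
real root, has rate $\Lambda(\theta^\vee)$. By the choice of $\Lambda$, two
successive steps cannot occur at the same time. So each bend is a single step.
A {\em sail} is a sequence of successive bends with increasing times. Define
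$$
G(v,w)=\sum_{\rm worms}e^{\wt},\qquad
S(v,w)=(-1)^{\ell(w)-\ell(v)}\sum_{\rm sails}e^{\wt},
$$
where the worms and the sails lead from $v$ to $w$. These matrices act on
series-valued functions on $W$ by $(Gf)(v)=\sum_wG(v,w)f(w)$, and similarly for
$S$. They are inverse to each other. Indeed, a nonempty sequence of bends
splits into a worm followed by a sail either in no way, or in two ways of
opposite signs; the same holds in the other order.

Let $\Delta(w)$ be the product of $1-e^{\gamma(u)}$ over the nonempty prefixes
$u$ of $w$. On functions whose values are Laurent polynomials, define operators
$\sigma_i$ by
$$
(\sigma_if)(v)=-x_i\,s_if(v),\qquad
(\sigma_if)(iv)=(1-x_i)\,s_if(v)-s_if(iv),
$$
where $v$ does not begin with $i$, and $s_i$ acts on the values of $f$. For
$w=i_1\cdots i_n$, write $\sigma_w=\sigma_{i_1}\cdots\sigma_{i_n}$. Let
$\delta$ be the indicator function of the empty word. The following analog of
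Proposition~\ref{pr:sail} is proved in Appendix~1.

\begin{prop} \label{pr:col}
$\Delta(w)S(v,w)=(\sigma_w\delta)(v)$ for all $v,w\in W$.
\end{prop}

The {\em cone} of $u\in W$ is the set of finite words with prefix $u$; let
$\chi_u$ be its indicator function. Fix $L\ge N\geq 1$, and work modulo terms
of height greater than $N$. The cones of the words of length $L$ and the
one-element sets of shorter words form a partition of $W$ into {\em blocks}.
Let $\mathcal C_L$ be the module of functions that are constant on blocks. It
is free, and the $\chi_u$ with $\ell(u)\le L$ form a basis.

\begin{prop} \label{pr:det}
The operator $G$ preserves $\mathcal C_L$, and its determinant there is
$\Phi^{-1}$.
\end{prop}

\begin{proof}
From the definition, $\sigma_i\chi_\emptyset=-x_i\chi_\emptyset$ and, for
$y\ne\emptyset$,
\begin{equation} \label{eq:sig}
\sigma_i\chi_y=
\begin{cases}
-\chi_y&\mbox{if $y$ begins with $i$},\\
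(1-x_i)\chi_{iy}-x_i\chi_y&\mbox{otherwise}.
\end{cases}
\end{equation}
Put $\psi_\emptyset=0$, and $\psi_u=\sigma_{u'}\chi_i$ for $u=u'i$. Since
$\delta=\chi_\emptyset-\sum_j\chi_j$ and $\sigma_i\chi_i=-\chi_i$, we have
\begin{equation} \label{eq:tel}
\sigma_w\delta=(-1)^{\ell(w)}e^{\rho-w\rho}\chi_\emptyset
+\psi_w-\sum_j\psi_{wj},
\end{equation}
where $j$ runs over the letters for which $wj$ is a word.

Expand $\psi_u$, for $u=i_1\cdots i_n$, by means of~\eqref{eq:sig}. We start
with $\chi_{i_n}$ and process the letters $i_{n-1},\ldots,i_1$ in turn. With
$\gamma_k=\gamma(i_1\cdots i_k)$, the letter $i_k$ is either put in front, with
the factor $1-e^{\gamma_k}$, or skipped, with the factor $-e^{\gamma_k}$, or
absorbed, with the factor $-1$. It can be absorbed only if $i_{k+1}$ was
skipped. Consequently:
\begin{itemize}
\item[(a)] $\psi_u$ is $\Delta(u')\chi_u$ plus a combination of the $\chi_y$
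with $0<\ell(y)<n$;
\item[(b)] all terms in the coefficient of $\chi_y$ have height at least
$(n-\ell(y))/2$.
\end{itemize}

Let $\Delta$ also denote multiplication by the function $w\mapsto\Delta(w)$,
and put $K=S\Delta$. By Proposition~\ref{pr:col}, $K\chi_u$ is the sum of
$\sigma_w\delta$ over the cone of $u$. This sum telescopes by~\eqref{eq:tel},
and by~(b) the remainder tends to zero at each $v\in W$. Hence
$$
K\chi_u=\psi_u+\Big(\sum_{w\ {\rm in\ the\ cone\ of}\ u}
(-1)^{\ell(w)}e^{\rho-w\rho}\Big)\chi_\emptyset .
$$
By (a), $K$ preserves $\mathcal C_L$ and is triangular in the basis
$(\chi_u)$. Its diagonal entries are $D$ for $u=\emptyset$, and $\Delta(u')$
for the other $u$.

As $L\ge N$, the function $\Delta$ is constant on blocks. So the operator
$\Delta$ is diagonal in the basis of block indicators, with entries
$\Delta(u)$, $\ell(u)\le L$. Thus $S=K\Delta^{-1}$ preserves $\mathcal C_L$.
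Since $\Delta(u)=\Delta(u')(1-e^{\gamma(u)})$, we get $\det S=\Phi$
from~\eqref{eq:den}. It remains to recall that $G=S^{-1}$.
\end{proof}

One more fact, proved in Appendix~2, allows us to pass from finite states to
periodic ones.

\begin{prop} \label{pr:ties}
Let $(\xi,\eta)$ be a periodic state, $\xi=yz^\infty$, and let $N$ be given.
For all large $n$, the worms from $(\xi,\eta)$ whose weights have height at
most $N$ are in bijection with such worms from the finite state $yz^n$. The
bijection preserves the weight and the product of the bends.
\end{prop}

\noindent{\em Proof of Theorem~\ref{tm:main}.}
Put $L=3N$ and allow rational coefficients. By Proposition~\ref{pr:det},
\begin{equation} \label{eq:log}
-\log\Phi=\sum_{m\ge1}\frac{(-1)^{m-1}}{m}\tr(G-1)^m .
\end{equation}
Choose any element $v_B$ in each block $B$. The trace of an endomorphism $Y$ of
$\mathcal C_L$ is the sum, over $B$, of the value at $v_B$ of $Y$ applied to
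the indicator of $B$. So $\tr(G-1)^m$ enumerates the sequences of $m$ nonempty
worms, laid end to end, that lead from some $v_B$ back into $B$.

Such a sequence has $r\le N$ steps, each of which inserts a letter at one of
the first $N$ positions. It therefore shifts all letters after the $N$th by $r$
places. One-element blocks contribute nothing. If $B$ is the cone of $u$, then
the last $2N$ letters of $u$ must have period $r$. By the theorem of Fine and
Wilf~\cite{FW}, $r$ is a multiple of the least period of these letters.
Continue $u$ with this least period to an infinite word $\xi=yz^\infty$, and
take $v_B=yz^n$ with $n$ large. Then a sequence returns to $B$ if and only if
its steps lead from $\xi$ to $\xi$. Conversely, each infinite word that admits
such a returning sequence arises from exactly one block. Two cases are
possible.

\smallskip
{\bf Case 1}: $z$ contains at least three letters. Apply
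Proposition~\ref{pr:ties} to each of the $m$ worms; only finitely many
intermediate states occur. We may thus count sequences of $m$ nonempty worms
from $(\xi,\eta)$ that return to $\xi$. Arrange their bends in a cycle, with
the first bend repeated at time $t_1/\kappa_g$. Call a junction of two
successive bends {\em good} if the time strictly decreases there. Since
$\kappa_g>1$, at least one junction is good.

\smallskip
{\bf Case 2}: $\xi=y(ij)^\infty$, where $y$ does not end with $i$ or $j$.
Inserting a third letter, or inserting anything before the last letter of $y$,
can never be undone. Neither $i$ nor $j$ fits inside the alternating tail. So
the steps insert $j$ and $i$ in turn, just after $y$, and their roots are
$y\alpha_j$ and $y\alpha_i$.

Use the notation of Section~\ref{sec:constr} for the colors $i,j$. As the tail
is built up from the empty word, the ratio $\varrho$ of the rate of a step to
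that of the preceding step changes by $\varrho\mapsto c_h-1/\varrho$, where $h$
is the color of the new step. Its first value exceeds $c_h$.
By~\eqref{eq:omega}, these ratios tend to the respective $\omega_h$ from above.
Hence, for large $n$, a bend of color $h$ with integer $k'$ occurs at a smaller
time than the preceding bend with integer $k$ if and only if
$k'\le\omega_hk$. Call the junction {\em good} in this case; this is
Axiom~(W1). Since $\omega_i\omega_j\ge1$, at least one junction of the cycle is
good.

\smallskip
In both cases, a term of~\eqref{eq:log} is a cycle of bends with a set of $m$
{\em cuts}, which contains all junctions that are not good. The cycle is rooted
at one of the cuts and is counted with coefficient $(-1)^{m-1}/m$.
Equivalently, we may root it at any of its $b$ junctions and use the
coefficient $(-1)^{m-1}/b$. For a fixed rooted cycle, sum $(-1)^{m-1}$ over the
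admissible nonempty sets of cuts. The result is 1 if all junctions are good.
Otherwise it is 0, because some junction is good and may be cut or not.
Therefore,
$$
-\log\Phi=\sum_{b\ge1}\frac1b
\sum_{\substack{\text{rooted closed worms}\\ \text{with $b$ junctions}}}e^{\wt}
=\sum_{C\ \rm primitive}\ \sum_{m\ge1}\frac{e^{m\wt C}}{m}.
$$
As $N$ is arbitrary, $\Phi=\prod_C(1-e^{\wt C})$, the product being over the
primitive closed worms. \hfill$\Box$

\section*{Appendix 1: A relation to Littelmann's paths}

Here we prove Proposition~\ref{pr:col}. It is a limiting form of the Chevalley
formula in equivariant $K$-theory (see~\cite{LS} for the Kac--Moody case), but
we derive it directly.

Let $\lambda$ be a strictly dominant integral weight. A
Lakshmibai--Seshadri (LS) path of shape $\lambda$ is a piecewise linear path
$\pi$ on $[0,1]$, starting at 0, whose directions $v\lambda$ strictly decrease
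in the Bruhat order. At a break point $a$, the two directions must be joined by
a chain of covering relations for each of which $a$ times the rate is an
integer. Put $h(a)=\pi(a)(\alpha_i^\vee)$. We use the following facts
from~\cite{Lit94}. The number $h(1)$ and the local minima of $h$ are integers.
The root operators $e_i,f_i$ are mutually inverse partial maps on the set of
LS paths. If $h\ge0$ and $h(1)=n$, then $e_i\pi=0$, the $i$-string of $\pi$ has
length $n$, and $f_i^j\pi$ is obtained by applying $s_i$ to the directions on
the intervals $U_1,\ldots,U_j$. Here $U_m$ runs from the last moment when
$h=m-1$ to the next moment when $h=m$.

Let $w$ not begin with $i$, and fix a bound on the heights of the weights under
consideration. Take $\lambda$ close to a large multiple of $\Lambda$. Then the
finitely many relevant times for $\lambda$ are small, and are ordered as those
for $\Lambda$. A sail from $v$ to $w$ of weight $\nu$ becomes an LS path with
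first direction $w\lambda$, last direction $v\lambda$ and endpoint
$w\lambda+\nu$, a bend at time $t$ giving a break point at $1-t$. All such LS
paths arise in this way, and the same holds with $iw$ in place of $w$.

For such a path $\pi$, the function $h$ first rises to a large value, and then
varies by a bounded amount. So $h>0$ on $(0,1]$. For bounded $d\ge0$, the path
$f_i^{n-d}\pi$ has first direction $s_iw\lambda$. It corresponds to a sail that
ends at $iw$ and has weight $s_i\nu+d\alpha_i$. Conversely, the path of a sail
ending at $iw$ begins with a long descent of $h$, followed by a bounded
variation. Hence it lies at a bounded distance $d$ from the end of its
$i$-string, and the first path of that string comes from a sail ending at $w$.
We obtain a bijection from the pairs $(d,\mbox{sail ending at }w)$ to the sails
ending at $iw$.

It remains to follow the last direction. Let $v$ not begin with $i$. If the
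last direction of $\pi$ is $s_iv\lambda$, then $h$ decreases at the end. The
last segment then lies outside all the $U_m$, and is never changed. If the last
direction is $v\lambda$, then $h$ increases at the end. Since local minima are
integers, $U_n$ ends at 1. So the last direction is reflected exactly when
$d=0$. Taking the signs into account, we get
$$
S(v,iw)=-\frac{x_i}{1-x_i}\,s_iS(v,w),\qquad
S(iv,iw)=s_iS(v,w)-\frac{1}{1-x_i}\,s_iS(iv,w).
$$
Multiply these relations by $\Delta(iw)=(1-x_i)\,s_i\Delta(w)$. Since
$S(\cdot,\emptyset)=\delta$, Proposition~\ref{pr:col} follows by induction on
$\ell(w)$.

\section*{Appendix 2: Periodic states}

{\em Proof of Lemma~\ref{lm:eig}.}
Using the invariant form, normalize the labels as
$\eta_k=(\eta,\alpha_k)/(\alpha_k,\alpha_k)^{1/2}$. Then $s_j$ changes the sign
of $\eta_j$ and adds $b_{jk}\eta_j$ to $\eta_k$ for $k\ne j$, where
$b_{jk}=\sqrt{a_{jk}a_{kj}}\ge2$. For a word beginning with $i$, use the
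coordinates $p_i=-\eta_i$, called the {\em head}, and $p_k=\eta_k+\eta_i$ for
$k\ne i$. They are positive for the weight $s_i\Lambda$. Putting a letter
$j\ne i$ in front of the word transforms them into
\begin{gather*}
p'_j=p_i+p_j,\qquad p'_i=(b_{ij}-2)p_i+(b_{ij}-1)p_j,\\
p'_k=p_k+b_{jk}p_i+(b_{jk}-1)p_j\quad(k\ne i,j).
\end{gather*}
This map has nonnegative coefficients and preserves strict positivity.

Let $I'$ be the set of letters of $z$. The coordinates indexed by $I'$ are
transformed among themselves. Start with a nonzero nonnegative vector of these
coordinates. Within one period the head becomes positive, and it remains so.
The cyclic word $z$ has three consecutive distinct letters. After they have
been put in front, all coordinates are positive. So a power of $z$ acts on
these coordinates by a positive matrix.

By the Perron--Frobenius theorem, the $I'$-coordinates of
$\kappa^{-n}z^n\Lambda$ converge to a positive eigenvector, which is unique up
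to a factor. We have $\kappa>1$, since the head strictly increases. During a
period, each of the other coordinates increases by a positive linear form in
the $I'$-coordinates. After division by $\kappa^n$, it therefore also has a
positive limit, determined by the eigenvector. Putting $y$ in front keeps all
coordinates positive, which gives the signs of the labels. Uniqueness of the
eigenvector shows that replacing $z$ by a power or a rotation changes $\eta$
only by a positive factor. Finally, $w\xi=y'z^\infty$, where $y'=wyz^{n}$ with
$n$ large. This gives the last assertion. \hfill$\Box$

\medskip
The difficulty in Proposition~\ref{pr:ties} is that a bend from a periodic
state may consist of several steps. We use two results of Dyer.

\begin{itemize}
\item[{\bf (D1)}] The subgroup generated by the reflections along a maximal
chain of a Bruhat interval does not depend on the chain~\cite[\S2]{Dy91}.
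\item[{\bf (D2)}] Label each covering relation $v\to vs_\theta$ by the positive
root $\theta$. For any reflection order, each Bruhat interval has exactly one
maximal chain with increasing labels~\cite[\S4]{Dy93}.
\end{itemize}

\noindent If $\zeta$ is any real weight, then ordering the positive real roots
by $\zeta(\theta^\vee)/\Lambda(\theta^\vee)$, and breaking ties by further
ratios of this kind, gives a reflection order~\cite{Dy93}.

\medskip
\noindent{\em Proof of Proposition~\ref{pr:ties}.}
Put $v=yz^n$. A {\em marked chain} is a sequence of successive steps together
with positive integers $k_j$ such that $\hgt(\sum k_j\gamma_j)\le N$. For large
$n$, the marked chains from $v$ and from $\xi$ form the same finite set. Each
marked step has an $\eta$-time and a $\Lambda$-time, namely $k_j$ divided by
its rate in the periodic and in the finite state, respectively. After
multiplication by $\kappa^n$, the $\Lambda$-time tends to the $\eta$-time.

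Thus, for large $n$, a marked chain is a worm from $v$ if and only if its
$\eta$-times weakly decrease, and its $\Lambda$-times decrease within each
group of equal $\eta$-times. These groups are bends of periodic states. So it
suffices to show that each bend $(g,t)$ of height at most $N$ is represented by
exactly one marked chain with decreasing $\Lambda$-times. Changing notation, we
may assume that the bend starts at $(\xi,\eta)$.

Let $\Gamma$ be any maximal chain of the Bruhat interval $[v,gv]$. The
reflections of a chain defining the bend fix $t\eta$ modulo $Q$. By~(D1), so do
the reflections of $\Gamma$. Real roots are primitive vectors of $Q$. Hence, if
we apply the reflections of $\Gamma$ successively to $\eta$, then at each step
$t$ times the value of the current weight on the coroot is an integer.

Among the letters inserted by $\Gamma$, consider the one, say $i$, that ends up
furthest to the right. When it is inserted, it is followed by a suffix $v''$ of
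the original word $v=pv''$. The value just mentioned is then
$(p^{-1}\eta)(\alpha_i^\vee)$. By Lemma~\ref{lm:eig}, it is nonzero, and it
tends to zero as the length of the prefix $p$ grows. Since $t$ times it is an
integer, $\ell(p)$ is bounded independently of $n$. So, for large $n$, the
chain $\Gamma$ is also a sequence of steps from $\xi$, and it represents the
bend $(g,t)$. The marked chains representing this bend are therefore exactly
the maximal chains of $[v,gv]$.

Put $\zeta=v^{-1}\eta$. A step $v_1\to v_1s_\theta$ in such a chain has the
integer $k=t\zeta(\theta^\vee)$, and its $\Lambda$-time is
$t\zeta(\theta^\vee)/\Lambda(\theta^\vee)$. By the choice of $\Lambda$, these
times are different for different $\theta$. Applying (D2) to the reflection
order defined by $-\zeta$, we find that exactly one maximal chain has
decreasing $\Lambda$-times. \hfill$\Box$

\end{document}
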